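\documentclass{amsart}
\usepackage[left=30mm,right=30mm,bottom=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ep}{\varepsilon}
\newcommand{\NL}{\mathrm{NL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ann}{Ann}

\begin{document}

\title[The Noether--Lefschetz theorem by height]{The Noether--Lefschetz theorem by height:\\ rational lines dominate}
\author{Claude}
\date{Autonomous unpublished manuscript}

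\begin{abstract}
How many smooth surfaces of degree $d$ in $\PP^3$, with integer coefficients of size at most $B$, have geometric Picard number greater than one? Such surfaces are known to form a thin set, but thinness alone can save at most one power of $B$ over the trivial bound. We solve the problem for every $d\ge5$, by proving an asymptotic formula with a power-saving error term. The true saving is $B^{d+1}$, and almost all of the surfaces in question contain a line defined over $\Q$. The proof combines the determinant method on \'etale covers, a sieve in which Poisson summation is applied twice, and the geometry of numbers.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge4$ be an integer, and let $V$ be the affine space of forms of degree $d$ in $x_0,\ldots,x_3$, which has dimension $N=\binom{d+3}{3}$. A nonsingular form $F$ defines a smooth surface $X_F\subset\PP^3$, and we write $\rho(F)$ for its Picard number over $\C$. This paper concerns the counting function
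\[
E_d(B):=|\{F\in V(\Z):\ \|F\|\le B,\ F\text{ nonsingular},\ \rho(F)\ge2\}|,
\]
in which $\|F\|$ is the largest absolute value of a coefficient of $F$. The trivial bound is $E_d(B)\ll B^N$.

The simplest way to force $\rho(F)\ge2$ is to make $X_F$ contain a line. The forms vanishing on a line $L\subset\PP^3$ make up a subspace $V_L$ of dimension
\[
n:=N-d-1 .
\]
If $L$ is defined over $\Q$, we set
\[
\Lambda_L:=V_L\cap V(\Z),\qquad
c(L):=\frac{\mathrm{vol}_n\{F\in V_L(\R):\|F\|\le1\}}{\det\Lambda_L}.
\]
Our main result is that this construction accounts for almost everything.

\begin{thm}\label{thm_main}
Let $d\ge5$. Put $\delta=3/40$ if $d=5$, and $\delta=1/2$ if $d\ge6$. The series $c_d=\sum_Lc(L)$, taken over all lines defined over $\Q$, converges to a positive number, and for every $\ep>0$,
\[
E_d(B)=c_dB^{N-d-1}+O_{d,\ep}(B^{N-d-1-\delta+\ep}).
\]
For all but $O_{d,\ep}(B^{N-d-1-\delta+\ep})$ of the forms counted by $E_d(B)$, the surface $X_F$ contains exactly one line, and this line is defined over $\Q$.
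\end{thm}

It follows that the same formula holds for the Picard number over $\Q$, or over any number field. The range $d\ge5$ covers all smooth surfaces of general type in $\PP^3$. As far as we are aware, no upper bound with exponent below $N-1$ was previously known for any $d$. For quintic surfaces, where $N=56$, the theorem shows that the correct exponent is $50$.

We do not settle the case $d=4$. There our arguments give only $B^{30}\ll E_4(B)\ll_\ep B^{100/3+\ep}$; see Remark \ref{remark_quartic}.

\subsection{Context of Theorem \ref{thm_main} within Noether--Lefschetz theory}

Let $U\subset V$ be the open set of nonsingular forms, and let $\NL\subset U(\C)$ be the set on which $\rho(F)\ge2$. The Noether--Lefschetz theorem states that $\NL$ is a countable union of proper closed subvarieties of $U$. This union is dense \cite{CHM88}, so the theorem by itself says nothing about a countable set such as $U(\Q)$. The largest components were found by Green and Voisin.

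\begin{thm}[\cite{Gre89,Voi88,Voi89}]\label{thm_GV}
Let $d\ge5$. The surfaces containing a line form a component of $\NL$ of codimension $d-3$, and those containing a plane conic form a component of codimension $2d-7$. Every other component has codimension at least $2d-6$.
\end{thm}

Theorem \ref{thm_main} is an arithmetic counterpart to this result. Three obstacles lie between the two statements. First, there are infinitely many components, and one must control those on which a form of height at most $B$ can lie. Second, the saving $B^{d+1}$ is not a matter of codimension: for $d=5$ every component has codimension at most $4$, and yet we must save more than $B^6$ on all but one of them. Third, a line on $X_F$ may have much larger height than $F$, so the main term does not follow by counting in each lattice $\Lambda_L$ separately.

\subsection{Context of Theorem \ref{thm_main} within the study of thin sets}

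Terasoma \cite{Ter85} and Andr\'e \cite{And96} used Hilbert irreducibility for $\ell$-adic representations to find fibres of a family in which the Picard number does not jump. Their method shows that $\NL\cap U(\Q)$ is thin in the sense of Serre; see \cite[\S8]{MP12}. The bound of Cohen \cite{Coh81}, \cite[Ch.~13]{Ser97} then gives $E_d(B)\ll B^{N-1/2}\log B$. General bounds for projective thin sets have since been improved \cite{BCSSV}, but they cannot go below $B^{N-1}$, since a hyperplane is thin. Much more is known when the base of the family is a curve, by work of Cadoret and Tamagawa \cite{CT12}.

The model for a sharp result about one particular thin set is van der Waerden's problem. There one counts polynomials whose Galois group is not the symmetric group, and expects those with a rational root to dominate. The corresponding upper bound was proved by Bhargava \cite{Bha25}. O'Dorney has recently posed the analogous problem for the Galois action on the $27$ lines of a cubic surface. He conjectures that the exponent is $16$, which is $N-d-1$ for $d=3$, and that surfaces with a rational line dominate \cite[Conj.~8.2, 8.3]{ODo26}. Theorem \ref{thm_main} establishes this behaviour for Picard numbers in all degrees $d\ge5$. It does not address the cubic case.

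\subsection{Overview of the method}

By a \emph{variety} in $V$ we mean an irreducible closed subvariety over $\overline\Q\subset\C$, and its degree is that of its projective closure. We call a variety $Z$ \emph{special} if $\emptyset\ne Z(\C)\cap U(\C)\subset\NL$, and \emph{invariant} if it is stable under the action of $\GL_4$ by linear substitutions. The first step replaces $\NL$ by a small number of such varieties.

\begin{prop}\label{prop_cover}
Let $d\ge4$ and $\ep>0$. The forms counted by $E_d(B)$ lie on $O_{d,\ep}(B^\ep)$ invariant special varieties, each of degree $O_{d,\ep}(1)$.
\end{prop}

We prove this in \S\ref{sec_cover} by the method of Ellenberg, Lawrence and Venkatesh \cite{ELV23}, who apply the determinant method repeatedly on \'etale covers of large degree; see also \cite{BM24,Mem26}. In their work it is integrality that allows a point to be lifted to a cover. Here the lift is supplied by the extra divisor class. To see that the cover has large degree, we split the cohomology into a fixed part and a varying part, as in \cite{And96}.

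The second step is a sieve. Let $V^*$ be the dual space of $V$. For functions $f$ on $V(\F_p)$ and $g$ on $V^*(\F_p)$, define
\[
\hat f(u)=p^{-N}\sum_Ff(F)e_p(\langle F,u\rangle),\qquad
\check g(F)=\sum_ug(u)e_p(\langle F,u\rangle),\qquad
\|f\|_s^s=p^{-N}\sum_F|f(F)|^s,
\]
and let $\|f\|_\infty=\max|f|$. We call a function \emph{homogeneous} if it is unchanged when its argument is multiplied by an element of $\F_p^\times$.

\begin{lemma}[Sieve lemma]\label{lemma_sieve}
Let $k>1$ and $0\le\tau<1$ be rational, and let $R,C>0$. Let $\mathcal A$ be a set of nonsingular forms $F\in V(\Z)$ with $\|F\|\le B$. Suppose that for each prime $p>d$ there are non-negative homogeneous functions $f_p$ on $V(\F_p)$ and $g_p$ on $V^*(\F_p)$ such that:
\begin{enumerate}[(i)]
\item $f_p(F)\ge p^R$ whenever $F\in\mathcal A$ is nonsingular modulo $p$;
\item $|\hat f_p(u)|^k\le g_p(u)$ for all $u$;
\item $\|\check g_p\|_{1/\tau}\le C$.
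\end{enumerate}
Then
\[
|\mathcal A|\ll_{d,k,\tau,R,C}B^{N-\kappa R},\qquad\text{where }\kappa=\frac{k}{k-1+\tau}.
\]
\end{lemma}

When $\tau=0$, condition (iii) just says that $\sum_ug_p(u)\le C$. Testing modulo a product of primes, applying Poisson summation, and sorting the frequencies by their geometry are standard features of the square and polynomial sieves \cite{HB84,BP24}; see also \cite{FK01}. We use a large but bounded number of primes, discard some of them after the first Poisson summation, and then apply Poisson summation again. The second application, which corresponds to $\tau>0$, is what allows us to reach $d=5$. We use the lemma to prove two bounds.

\begin{prop}\label{prop_invariant}
Let $d\ge4$, and let $Z\subset V$ be an invariant variety of degree at most $D$ and codimension at least $R$, where $R$ is a positive integer. The number of nonsingular $F\in Z\cap V(\Z)$ with $\|F\|\le B$ is
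\[
\ll_{d,D}B^{N-R-2R/(R+2)}.
\]
If $d=5$ and $R=4$, this number is $\ll_DB^{50-6/65}$.
\end{prop}

\begin{prop}\label{prop_conic}
Let $d\ge5$. The number of nonsingular $F\in V(\Z)$ with $\|F\|\le B$ such that $X_F$ contains a plane conic defined over $\Q$ is $O_d(B^{n-\delta})$.
\end{prop}

It is essential that Proposition \ref{prop_invariant} does not depend on the equations of $Z$, since the varieties in Proposition \ref{prop_cover} change with $B$.

The last step is the main term. For a line $L$ defined over $\Q$, let $N_L(B)$ be the number of nonsingular $F\in\Lambda_L$ with $\|F\|\le B$.

\begin{prop}\label{prop_lines}
Let $d\ge5$. Then $c_d<\infty$, and $\sum_LN_L(B)=c_dB^n+O_d(B^{n-1})$.
\end{prop}

Here lines of large height are controlled by a factorization of the discriminant on $V_L$. We prove the sieve lemma in \S\ref{sec_sieve} and the last three propositions in \S\S\ref{sec_orbits}--\ref{sec_lines}. Theorem \ref{thm_main} is deduced in \S\ref{sec_final}.

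\subsection{Notation}
We write $e_p(t)=e^{2\pi it/p}$, and always assume $B\ge1$. All implied constants may depend on $d$. We let $\Disc F$ be the resultant of the four partial derivatives of $F$. It is an $\SL_4$-invariant form of degree $4(d-1)^3$ on $V$, with integer coefficients. In characteristic $0$ or $p>d$, it vanishes exactly when $F$ is singular. We use without comment Gelfond's inequality: if $K$ divides a nonzero polynomial $F$ over $\Z$, and the degree and number of variables are bounded, then $\|K\|\ll\|F\|$.

\section{Reduction to special varieties of bounded degree}\label{sec_cover}

In this section we prove Proposition \ref{prop_cover}. The determinant method enters through the following theorem of Broberg \cite{Bro04}; see \cite[Thm.~2.6]{ELV23}.

\begin{thm}\label{thm_Broberg}
Let $Y\subset\PP^m_\Q$ be a geometrically irreducible closed subvariety of dimension $r\ge1$ and degree $\Delta$, and let $\eta>0$. The rational points of $Y$ of height at most $T$ lie on $O_{m,\Delta,\eta}(T^{(r+1)\Delta^{-1/r}+\eta})$ hypersurfaces of degree $O_{m,\Delta,\eta}(1)$, none of which contains $Y$.
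\end{thm}

\subsection{Monodromy orbits of divisor classes}

Let $\HH$ be the local system on $U(\C)$ whose fibre $\HH_F$ is the orthogonal complement of the hyperplane class in the lattice $H^2(X_F(\C),\Z(1))$. By the Lefschetz theorem on $(1,1)$-classes, $F\in\NL$ if and only if $\HH_F$ contains a nonzero Hodge class. For a variety $Z$ that meets $U$, let $Z^\circ$ be the smooth locus of $Z\cap U$, and let $\Gamma_Z$ be the monodromy group of $\HH$ on $Z^\circ(\C)$. Since $\NL$ is a countable union of closed subvarieties, $Z$ is special as soon as $\NL$ contains a nonempty Zariski open subset of $Z(\C)$.

\begin{lemma}\label{lemma_monodromy}
Given $D$ and $M$, there is an integer $\ell\ge1$ with the following property. Let $Z$ be a variety of degree at most $D$ that meets $U$ and is not special. Let $F\in Z^\circ(\C)$, and let $\alpha\in\HH_F\setminus2\HH_F$ be a Hodge class. Then the $\Gamma_Z$-orbit of $\alpha$ in $\HH_F/2^\ell\HH_F$ has at least $M$ elements.
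\end{lemma}

\begin{proof}
Consider the triple formed by the lattice $\HH_F$, its intersection form, and the group $\Gamma_Z$. We first show that only finitely many triples occur, up to isomorphism. The projective closures of varieties of degree at most $D$ have finitely many Hilbert polynomials \cite[Lemma~2.4(a)]{ELV23}. Hence the sets $Z^\circ$ are among the fibres of a single family $\mathcal Z\subset S\times U$ over a base $S$ of finite type. By generic topological triviality \cite[Cor.~5.1]{Ver76} and Noetherian induction, $S(\C)$ is a finite union of path-connected sets over each of which $\mathcal Z(\C)$ is a locally trivial fibration. Two fibres over the same set are homeomorphic in such a way that their inclusions in $U(\C)$ are homotopic, so they give isomorphic triples. It is therefore enough to find $\ell$ for one triple.

Let $W\subset\HH_F\otimes\Q$ be the subspace of vectors with finite $\Gamma_Z$-orbit. It is the space of invariants of a subgroup of finite index. By the theorem of the fixed part \cite[Cor.~4.1.2]{Del71}, $W$ defines a constant sub-variation of Hodge structure on the corresponding finite \'etale cover of $Z^\circ$. The intersection form is a polarization up to sign, so $\HH_F\otimes\Q=W\oplus W^\perp$ as Hodge structures. The component of $\alpha$ in $W$ is then a Hodge class at every point of the cover. As $Z$ is not special, this component is zero. Thus $\alpha$ lies in the saturated sublattice $\Lambda=W^\perp\cap\HH_F$, which depends only on the triple.

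Let $K_\ell$ be the set of $\beta\in\Lambda\otimes\Z_2$ that are not divisible by $2$ and whose orbit modulo $2^\ell$ has fewer than $M$ elements. These sets are compact and decreasing. An element of all of them would be a nonzero vector fixed by a subgroup of finite index in $\Gamma_Z$. Such a subgroup fixes no nonzero vector of $\Lambda\otimes\Q$, and hence none of $\Lambda\otimes\Q_2$. So some $K_\ell$ is empty.
\end{proof}

\subsection{Lowering the dimension}

\begin{lemma}\label{lemma_cut}
Let $Z$ be a variety of dimension $r$ and degree at most $D$ that meets $U$ and is not special. The forms in $Z$ that are counted by $E_d(B)$ lie on $O_{D,\ep}(B^\ep)$ varieties of dimension less than $r$ and degree $O_{D,\ep}(1)$.
\end{lemma}

\begin{proof}
If $r=0$ there are no such forms. If $Z$ is not defined over $\Q$, its rational points lie in its intersection with a conjugate, and B\'ezout's theorem suffices. The singular points of $Z$ lie on $O_D(1)$ varieties of smaller dimension and degree $O_D(1)$, by \cite[Lemma~2.4(d)]{ELV23}. We may thus assume that $r\ge1$, that $Z$ is defined over $\Q$, and that our forms lie in $Z^\circ$.

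For $F\in U(\Q)$, the Picard group of $X_F$ is the same over $\overline\Q$ as over $\C$, and it is free of bounded rank. The Galois group acts on it through a finite group, whose order is at most some $C_0=C_0(d)$ by Minkowski's bound. Choose $M$ with $(N+1)M^{-1/N}\le\ep/2$, and let $\ell$ be given by Lemma \ref{lemma_monodromy} for the parameters $D$ and $C_0M$. Let $Y\to U$ be the finite \'etale cover, defined over $\Q$, whose geometric fibre at $F$ is the set of subsets of $H^2_{\text{\'et}}(X_{F},\mu_{2^\ell})$. It depends only on $d,D,\ep$, and so will all implied constants in this proof.

Let $F\in Z^\circ$ be counted by $E_d(B)$, and choose an indivisible divisor class $\alpha\in\HH_F$. The Galois orbit of its image in $H^2_{\text{\'et}}(X_{F,\overline\Q},\mu_{2^\ell})$ is a set of at most $C_0$ elements, and it defines a point $y\in Y(\Q)$ above $F$. The $\Gamma_Z$-translates of this set cover the orbit of $\alpha$ modulo $2^\ell$, so there are at least $M$ of them. Let $Y'$ be the connected component of $Y\times_UZ^\circ$ containing $y$. It is smooth and has a rational point, so it is geometrically irreducible. Its degree over $Z^\circ$ is therefore at least $M$. There are $O(1)$ components, and we treat each such $Y'$ separately.

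The scheme $U$ is affine. Choose generators $t_1,\ldots,t_s$ of $\mathcal O(Y)$ as an $\mathcal O(U)$-algebra. After multiplying them by a positive integer and a power of $\Disc$, we may assume that they are integral over the polynomial ring $\Z[V]$. Then each $t_j(y)$ is an integer of size $O(B^e)$, for some positive integer $e=O(1)$. Embed $Y$ in a projective space by means of the $t_j$ together with all monomials of degree at most $e$ in the coefficients of $F$. The point $y$ has height $O(B^e)$.

The closure of $Y'$ has degree $O(1)$ by B\'ezout's theorem, and we claim that its degree is at least $Me^r$. Indeed, the linear projection that forgets the $t_j$ maps $Y'$, with degree at least $M$, onto an open part of the $e$-th Veronese image of $Z$. This image has degree at least $e^r$. Pulling back a general linear space of codimension $r$ gives a linear section with at least $Me^r$ isolated points, which proves the claim.

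We now apply Theorem \ref{thm_Broberg} with $T\asymp B^e$ and $\eta=\ep/(2e)$. The points $y$ lie on
\[
\ll B^{e(r+1)(Me^r)^{-1/r}+\ep/2}=B^{(r+1)M^{-1/r}+\ep/2}\le B^\ep
\]
hypersurfaces of bounded degree that do not contain $Y'$. Projecting the components of these hypersurface sections to $V$, and taking closures, gives the required varieties.
\end{proof}

To prove Proposition \ref{prop_cover}, we start with $Z=V$ and apply Lemma \ref{lemma_cut} repeatedly. At each stage we keep the special varieties, discard those that do not meet $U$, and cut the others again. The process stops after at most $N+1$ stages, with $O(B^{(N+1)\ep})$ special varieties of bounded degree. Finally we replace each $Z$ by the closure of $\GL_4\cdot Z$. This is irreducible and invariant, and it is special because $\NL$ is invariant. Its degree is bounded, since it is the closure of the image of $\mathbb A^{16}\times Z$ under a polynomial map of degree $d+1$. Redefining $\ep$ finishes the proof.

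\section{Proof of the sieve lemma}\label{sec_sieve}

We need two elementary facts. The first is that for non-negative numbers $t_p$ indexed by a set $\mathcal P$ of size $m$, and for $1\le a\le m$,
\begin{equation}\label{select}
\prod_{p\in\mathcal P}t_p\le\sum_{\mathcal S\subset\mathcal P,\ |\mathcal S|=a}\ \prod_{p\in\mathcal S}t_p^{m/a}.
\end{equation}
This is seen by letting $\mathcal S$ index the $a$ largest numbers.

For the second, let $q$ be squarefree, and let $\varphi_p$ be a non-negative homogeneous function on $\F_p^N$ for each $p\mid q$. Then for $X\ge1$,
\begin{equation}\label{poisson}
\sum_{\substack{x\in\Z^N\\ \|x\|\le X}}\prod_{p\mid q}\varphi_p(x)\ll
\Big(\frac Xq\Big)^N\sum_{\substack{y\in\Z^N\\ \|y\|\ll q/X}}\prod_{p\mid q}\Big|\sum_{x\in\F_p^N}\varphi_p(x)e_p(\langle x,y\rangle)\Big|.
\end{equation}
To prove this, insert a weight $w(x/X)$, where $w$ is a non-negative Schwartz function that is at least $1$ on $[-1,1]^N$ and has compactly supported Fourier transform. Then apply Poisson summation. The complete sum factors by the Chinese remainder theorem, and homogeneity removes the resulting twists by units.

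Now choose a positive integer $m$ such that $a=m/k$ and $b=\tau a$ are integers. Define $P$ by $B=P^{m-a+b}$, so that $P^m=B^\kappa$. We may assume that $B$ is large. For $F\in\mathcal A$, the nonzero integer $\Disc F$ has $O(1)$ prime factors in $[P,2P]$. We can therefore fix $O(1)$ disjoint sets, each consisting of $m$ primes in $[P,2P]$, such that every $F\in\mathcal A$ is nonsingular modulo all the primes in one of the sets. By (i), it suffices to show for each such set $\mathcal P$ that
\[
\Sigma:=B^{-N}\sum_{\|F\|\le B}\prod_{p\in\mathcal P}f_p(F)\ll1,
\]
since then $|\mathcal A|\ll B^NP^{-mR}=B^{N-\kappa R}$.

By (\ref{poisson}), (\ref{select}) and (ii),
\[
\Sigma\ll\sum_{\|u\|\ll P^{a-b}}\prod_{p\in\mathcal P}|\hat f_p(u)|
\le\sum_{|\mathcal S|=a}\ \sum_{\|u\|\ll P^{a-b}}\prod_{p\in\mathcal S}g_p(u).
\]
We apply (\ref{poisson}) to the inner sum, now with a modulus of size $P^a$. This bounds it by a constant times
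\begin{equation}\label{second}
P^{-bN}\sum_{\|F\|\ll P^b}\prod_{p\in\mathcal S}|\check g_p(F)|.
\end{equation}
If $b=0$, this is $O(1)$ by (iii). If $b\ge1$, we use (\ref{select}) again to pass to subsets $\mathcal S'\subset\mathcal S$ of size $b$, with exponent $a/b=1/\tau$. The range of $F$ is covered by $O(1)$ complete sets of residues modulo $\prod_{p\in\mathcal S'}p$. Hence (\ref{second}) is
\[
\ll\sum_{\mathcal S'}\prod_{p\in\mathcal S'}\|\check g_p\|_{1/\tau}^{1/\tau}\ll1.
\]
This proves Lemma \ref{lemma_sieve}.

\section{Estimates for exponential sums over orbits}\label{sec_orbits}

In this section we prove Proposition \ref{prop_invariant}. Let $p>d$ be prime. We identify $V^*(\F_p)$ with the space of forms of degree $d$ in variables $y_0,\ldots,y_3$, through the pairing $\langle F,u\rangle=F(\partial/\partial y)u/d!$. The group $G=\F_p^\times\times\GL_4(\F_p)$ acts on $V(\F_p)$ by $F\mapsto t\,F\circ\gamma$. The dual action is also by scalars and linear substitutions. Define
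\[
\sigma(F,u)=\frac1{|G|}\sum_{(t,\gamma)\in G}e_p(t\langle F\circ\gamma,u\rangle)
=\frac1{|Gu|}\sum_{v\in Gu}e_p(\langle F,v\rangle),
\]
and write $\sigma_u$ for the function $F\mapsto\sigma(F,u)$. Sums of this kind were studied for prehomogeneous vector spaces by Taniguchi and Thorne \cite{TT20}.

\begin{lemma}\label{lemma_sigma}
Let $u\ne0$.
\begin{enumerate}[(i)]
\item If $F\ne0$, then $\sigma(F,u)\ll p^{-1}$.
\item If $F$ is absolutely irreducible, then $\sigma(F,u)\ll p^{-3/2}$.
\item If $F$ is nonsingular, then $\sigma(F,u)\ll p^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $p>d$, the form $u$ takes a nonzero value on $\F_p^4$. Moving $u$ within its orbit, we may assume that $\langle x_0^d,u\rangle=1$. Put $\Phi(\gamma)=\langle F\circ\gamma,u\rangle$, a form of degree $d$ in the $16$ entries of $\gamma$. If $z$ is the first column of $\gamma$, then $\Phi$ equals $F(z)$ plus terms of lower degree in $z$. In particular $\Phi$ specializes to $F(z)$ when the other columns are zero. So if $F\ne0$, then $\Phi$ is not divisible by $\det\gamma$; and if $F$ is absolutely irreducible, then so is $\Phi$.

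We use the standard device of summing over scalars to reduce to a point count, as for instance in \cite[\S4]{BP24}. It gives
\[
\sigma(F,u)=\frac{p\theta-1}{p-1},
\]
where $\theta$ is the proportion of $\gamma\in\GL_4(\F_p)$ with $\Phi(\gamma)=0$. In case (i) we have $\theta\ll p^{-1}$. In case (ii), the Lang--Weil estimate \cite{LW54} shows that $\Phi$ has $p^{15}+O(p^{29/2})$ zeros. Of these $O(p^{14})$ have $\det\gamma=0$, so $\theta=p^{-1}+O(p^{-3/2})$.

For (iii) we use Deligne's theorem \cite[Thm.~8.4]{Del74}: if a polynomial of degree $d<p$ in $r$ variables has nonsingular leading form, then its complete exponential sum is at most $(d-1)^rp^{r/2}$ in absolute value. Fix $t$ and the last three columns of $\gamma$, which span a hyperplane $\Pi\subset\F_p^4$. The sum over $z\notin\Pi$ is the sum over $\F_p^4$ minus the sum over $\Pi$. The former is $O(p^2)$. The latter is $O(p^{3/2})$ unless $\Pi$ is tangent to $X_F$, in which case it is at most $p^3$. The tangent planes lie on the dual variety, which has bounded degree, so they form a proportion $O(p^{-1})$ of all planes. Averaging over $\Pi$ gives (iii).
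\end{proof}

\subsection{The general bound}

Let $Z$ be as in Proposition \ref{prop_invariant}, and let $\Omega_p\subset V(\F_p)$ be the set of nonsingular reductions of points of $Z\cap V(\Z)$. This set is $G$-invariant, as one sees by lifting $t$ and $\gamma$ to $\Z$ and noting that $Z$ is a cone. Take the flat closure of $Z$ in projective space over the ring of integers of a field of definition. Its fibre at a prime above $p$ has pure dimension $\dim Z$ and degree at most $D$. Therefore $|\Omega_p|\le Dp^{N-R}$ for every $p$.

Let $f_p=p^R\mathbf 1_{\Omega_p}$, which satisfies condition (i) of Lemma \ref{lemma_sieve}. By Parseval's identity and invariance,
\begin{equation}\label{f_facts}
\hat f_p(0)\ll_D1,\qquad\sum_u|\hat f_p(u)|^2\ll_Dp^R,\qquad
\hat f_p(u)=p^{-N}\sum_Ff_p(F)\sigma(F,u).
\end{equation}
Lemma \ref{lemma_sigma}(iii) now gives
\begin{equation}\label{f_sup}
\hat f_p(u)\ll_Dp^{-2}\qquad(u\ne0).
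\end{equation}
Hence $\sum_u|\hat f_p(u)|^k\ll_D1$ for $k=2+R/2$. We apply Lemma \ref{lemma_sieve} with this $k$, with $\tau=0$, and with $g_p=|\hat f_p|^k$. Since $\kappa R=R+2R/(R+2)$, the first assertion of Proposition \ref{prop_invariant} follows.

\subsection{Orbits of quintic frequencies}

For the rest of this section $d=5$, so that $N=56$. Let $h_1(u)$ be the dimension of the span of the first partial derivatives of $u$. This is the least number of linear forms in which $u$ can be written. We say that a nonzero $u$ has:
\begin{itemize}
\item \emph{type I} if over $\overline\F_p$ it is a product of powers of at most two linear forms;
\item \emph{type II} if $h_1(u)=2$ and, as a binary form, $u$ has at least three distinct roots;
\item \emph{type III} if $h_1(u)\ge3$.
\end{itemize}
There are $O(p^7)$ frequencies of type I. For the other two types we bound a moment of $\sigma_u$.

\begin{lemma}\label{lemma_III}
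If $u$ has type III, then $\|\sigma_u\|_2^2\ll p^{-10}$.
\end{lemma}

\begin{proof}
We have $\|\sigma_u\|_2^2=|Gu|^{-1}$. The stabilizer of $u$ in $\GL_4$ is defined by equations of bounded degree, so it suffices to show that its dimension is at most $6$. Work over $\overline\F_p$, and let $W$ be the span of the partial derivatives of $u$. The tangent space to the stabilizer is the kernel of the map $(\xi_{ij})\mapsto\sum\xi_{ij}y_i\partial_ju$. We must therefore show that $\sum_iy_iW$ has dimension at least $10$.

If $h_1(u)=4$, then $W$ has a basis with four distinct leading monomials. Two distinct monomials of degree $4$ have at most one common multiple of degree $5$. So at least $16-6=10$ leading monomials occur in $\sum_iy_iW$.

If $h_1(u)=3$, we may assume that $u$ involves only $y_0,y_1,y_2$. The space $y_3W$ contributes three independent dimensions, so we need $y_0W+y_1W+y_2W$ to have dimension at least $7$. Let $u_0$ be the product of the distinct irreducible factors of $u$. Then $\deg u_0\ge3$, since $u$ is neither a binary form nor a power of a quadric. As $p>5$, the greatest common divisor of the partial derivatives is $u/u_0$. Dividing $W$ by it, we obtain a space of forms of degree at least $2$, with a basis $w_1,w_2,w_3$ in which $w_1$ and $w_2$ are coprime. The six forms $y_iw_1,y_iw_2$ with $i\le2$ are then independent. The ideal $(w_1,w_2)$ is saturated and does not contain $w_3$, so it does not contain all three of the forms $y_iw_3$. This gives a seventh dimension.
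\end{proof}

\begin{lemma}\label{lemma_II}
If $u$ has type II, then $\|\sigma_u\|_4^4\ll p^{-15}$.
\end{lemma}

\begin{proof}
For a line $L\subset\PP^3$ over $\F_p$, the space $V_L^\perp$ is dual to the space of binary quintics on $L$. Each element of $Gu$ lies in $V_L^\perp$ for exactly one $L$, and each $V_L^\perp$ contains the same number $M$ of them. A binary quintic with three distinct roots has a stabilizer of bounded order in $\GL_2$. Thus $M\asymp p^4$ and $|Gu|\asymp p^8$. Since $Gu=-Gu$, it remains to show that the equation
\begin{equation}\label{energy}
u_1+u_2+u_3+u_4=0,\qquad u_j\in Gu,
\end{equation}
has $O(p^{17})$ solutions.

Let $L_1,\ldots,L_t$ be the distinct lines attached to a solution, and let $v_i\in V_{L_i}^\perp$ be the sum of those $u_j$ attached to $L_i$. The $L_i$ and $v_i$ determine the solution up to $O(M^{4-t})$ choices. Let $j_i$ be the number of lines among $L_1,\ldots,L_{i-1}$ that meet $L_i$. We claim that
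\begin{equation}\label{intersection}
\dim\Big(V_{L_i}^\perp\cap\sum_{l<i}V_{L_l}^\perp\Big)\le j_i.
\end{equation}
For $l<i$, let $A_l$ run over the linear forms vanishing on $L_l$. The restriction of $A_l$ to $L_i$ is an arbitrary linear form if the two lines are skew. If they meet, it is an arbitrary multiple of a fixed nonzero linear form. So the restrictions to $L_i$ of the quintics divisible by a product $A_1\cdots A_{i-1}$ span a subspace of codimension $j_i$ in the binary quintics. All these quintics are orthogonal to $\sum_{l<i}V_{L_l}^\perp$, and (\ref{intersection}) follows.

Given the lines, the equation $v_1+\cdots+v_t=0$ thus has at most $p^{j_1+\cdots+j_t}$ solutions. Given $j_i$ and the earlier lines, there are $O(p^{4-\min(j_i,2)})$ choices for $L_i$. Since $j_i\le i-1$, only $j_4$ can exceed $2$, and it is at most $3$. So (\ref{energy}) has $\ll\sum_{t\le4}p^{4t+1}M^{4-t}\ll p^{17}$ solutions.
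\end{proof}

\subsection{The bound for quintics}

Let $R=4$, and let implied constants depend on $D$. We take
\[
k=11/4,\qquad\tau=1/18,\qquad g_p=|\hat f_p|^{k}.
\]
As $g_p$ is $G$-invariant, we have $\check g_p=g_p(0)+\sum_{u\ne0}g_p(u)\sigma_u$, and so
\begin{equation}\label{g_quintic}
\|\check g_p\|_{18}\ll1+\sum_{u\ne0}|\hat f_p(u)|^{11/4}\|\sigma_u\|_{18}.
\end{equation}
The reducible quintics form an algebraic set of dimension $\max(4+35,10+20)-1=38$. So a proportion $O(p^{-18})$ of all $F$ fail to be absolutely irreducible. By Lemma \ref{lemma_sigma}(i) and (ii), we have $\|\sigma_u\|_{18}\ll p^{-3/2}$ for all $u\ne0$. More precisely, for $s\in\{2,4\}$,
\[
\|\sigma_u\|_{18}^{18}\ll p^{-56}+p^{-36}+p^{-\frac32(18-s)}\|\sigma_u\|_s^s .
\]
Also, (\ref{f_facts}) and H\"older's inequality give $\hat f_p(u)\ll p^{4/s}\|\sigma_u\|_s$. Together with (\ref{f_sup}) and Lemmas \ref{lemma_III} and \ref{lemma_II}, these estimates yield the following upper bounds.
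\[
\begin{array}{c|ccc}
&\text{type I}&\text{type II}&\text{type III}\\ \hline
|\hat f_p(u)|&p^{-2}&p^{-11/4}&p^{-3}\\
\|\sigma_u\|_{18}&p^{-3/2}&p^{-2}&p^{-17/9}
\end{array}
\]
Type I contributes $O(p^{7-11/2-3/2})=O(1)$ to (\ref{g_quintic}). For the other types we write $|\hat f_p|^{11/4}=|\hat f_p|^2|\hat f_p|^{3/4}$ and use $\sum_u|\hat f_p(u)|^2\ll p^4$. Type II contributes $O(p^{4-33/16-2})$ and type III contributes $O(p^{4-9/4-17/9})$, and both are $O(1)$.

Lemma \ref{lemma_sieve} therefore applies, with $\kappa=99/65$. Since $56-4\kappa=50-6/65$, Proposition \ref{prop_invariant} is proved.

\section{Estimating the contribution of conics}\label{sec_conics}

We now prove Proposition \ref{prop_conic}. For $d\ge7$ it follows from Proposition \ref{prop_invariant} with $R=2d-7$, because then $R+2R/(R+2)\ge d+3/2$. So let $d\in\{5,6\}$, and again put $R=2d-7$.

\subsection{The sieve weights}

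By a conic over $\F_p$ we mean an ideal $(A,Q)$, where $A$ is a nonzero linear form and $Q$ is a quadratic form not divisible by $A$. Singular conics are allowed. There are $\asymp p^8$ conics, and each has codimension $2d+1$ in degree $d$. Let $\nu_p(F)$ be the number of these ideals that contain $F$, and put $f_p=p^R\nu_p$.

Suppose that $F\in V(\Z)$ and that $X_F$ contains a conic $(A,Q)$ over $\Q$. After a substitution in $\GL_4(\Z)$ we may take $A=x_3$, and $Q\in\Z[x_0,x_1,x_2]$ primitive. By Gauss's lemma $Q$ divides $F(x_0,x_1,x_2,0)$ over $\Z$. So $\nu_p(F)\ge1$ for all $p$, and condition (i) of Lemma \ref{lemma_sieve} holds.

For $u\in V^*(\F_p)$, let $\Ann(u)$ be the ideal of polynomials $K$ with $K(\partial/\partial y)u=0$, and let $h_i=h_i(u)$ be its codimension in degree $i$. This agrees with the earlier definition of $h_1$, and we have $h_2\le\binom{h_1+1}2$. An ideal generated by forms of degree at most $2$ is contained in $\Ann(u)$ exactly when its part of degree $d$ is orthogonal to $u$. Hence
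\[
\phi(u):=\hat f_p(u)=p^{-8}|\{\text{conics }(A,Q)\subset\Ann(u)\}|,\qquad\check\phi=p^R\nu_p.
\]
Here $A$ is chosen from a space of dimension $4-h_1$, and then $Q$ modulo $A$ from a space of dimension $6-h_2$. So
\begin{equation}\label{phi}
\phi(u)\asymp p^{-h_1-h_2}\quad\text{if }h_1\le3\text{ and }h_2\le5,\qquad\phi(u)=0\quad\text{otherwise}.
\end{equation}

To majorize $\phi$ when $h_2\le4$ we need a second weight. By a \emph{pencil} we mean an ideal $J=(A,Q,Q')$ with $Q,Q'$ independent modulo $A$. Each plane $A=0$ carries $\asymp p^8$ pencils. Put
\[
\psi(u):=p^{-11}|\{\text{pencils }J\subset\Ann(u)\}|.
\]
Counting as before,
\begin{equation}\label{psi}
\psi(u)\asymp p^{-h_1-2h_2}\quad\text{if }h_1\le3\text{ and }h_2\le4.
\end{equation}

\begin{lemma}\label{lemma_psi}
For $d\in\{5,6\}$ we have $\check\psi(0)\ll p^4$. For $d=5$ and $F\ne0$ we have $\check\psi(F)\ll p$.
\end{lemma}

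\begin{proof}
Call $J$ \emph{proper} if $Q$ and $Q'$ are coprime modulo $A$. A proper pencil has codimension $4$ in degree $d$. Any other pencil has the form $(A,lm_1,lm_2)$ with $l,m_1,m_2$ linear, and has codimension $d+2$. There are $O(p^7)$ of the latter. By orthogonality,
\[
\check\psi(F)=p^{-7}|\{J\ni F:\ J\text{ proper}\}|+p^{d-9}|\{J\ni F:\ J\text{ not proper}\}|.
\]
This gives the first assertion.

Now let $d=5$ and $F\ne0$. If $F\in(A,lm_1,lm_2)$, then $F$ vanishes on the line $A=l=0$. The surface $F=0$ has $O(p^2)$ points, and so it contains $O(p^2)$ lines, as one sees by counting pairs of points. Given the line, there are $O(p)$ choices of plane and $O(p^2)$ choices for the span of $m_1,m_2$. The second term is thus $O(p^{-4+5})=O(p)$.

It remains to show that $F$ lies in $O(p^8)$ proper pencils. The $O(1)$ planes with $A\mid F$ are acceptable. For each other plane we need the bound $O(p^5)$. Suppose that the pencil has a smooth member $Q$ not dividing $F$ modulo $A$. There are $O(p^5)$ choices for $Q$. The pencil is determined by the divisor that $Q'$ cuts on the conic $A=Q=0$. This divisor is contained in the divisor of $F$, so there are $O(1)$ choices for it.

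If there is no such member, then at most two members are smooth. As $p\ge7$, the determinant, a cubic form on the pencil, vanishes identically. In odd characteristic, a pencil of singular conics with no common component has a common singular point. There are $O(p^2)$ choices for the point and then $O(p^2)$ for the pencil, which is again acceptable.
\end{proof}

Let $\mathcal V$ be the set of $u$ with $h_1(u)=1$. It is a single $G$-orbit of size $\asymp p^4$, on which $h_2=1$. The support of $\phi$ consists of four parts: the origin; the set $\mathcal V$; the set where $h_1\in\{2,3\}$ and $h_2\le4$; and the set where $(h_1,h_2)=(3,5)$.

\subsection{The case $d=6$}

By (\ref{phi}) and (\ref{psi}), applied to these four parts in turn,
\[
\phi^3\ll\mathbf 1_{\{0\}}+p^{-6}\mathbf 1_{\mathcal V}+p^{-4}\psi+p^{-16}\phi.
\]
We have $\sum_u\psi(u)\ll p^4$ by Lemma \ref{lemma_psi}, and $\sum_u\phi(u)=p^5\nu_p(0)\ll p^{13}$. So $\sum_u\phi(u)^3\ll1$. Lemma \ref{lemma_sieve} with $k=3$ and $\tau=0$ gives the bound $B^{N-15/2}=B^{n-1/2}$.

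\subsection{The case $d=5$}

Here $R=3$, and we take $k=9/5$ and $\tau=4/45$. On the third part of the support we have $4h_1\ge h_2+5$, because $h_2\le3$ when $h_1=2$. Equivalently, $k(h_1+h_2)\ge h_1+2h_2+1$. Hence $\phi^k\le g_p$, where $g_p$ is a suitable constant multiple of
\begin{equation}\label{g_conic}
\mathbf 1_{\{0\}}+p^{-18/5}\mathbf 1_{\mathcal V}+p^{-1}\psi+p^{-32/5}\phi.
\end{equation}
We check condition (iii) term by term. The first term has transform $1$. In the norm $\|\cdot\|_{1/\tau}$ the point $F=0$ has weight $p^{-56\tau}$, and $56\tau>23/5$. So Lemma \ref{lemma_sigma}(i) and Lemma \ref{lemma_psi} give
\[
\|\check{\mathbf 1}_{\mathcal V}\|_{1/\tau}\ll p^3,\qquad\|\check\psi\|_{1/\tau}\ll p,
\]
which suffices for the second and third terms.

For the last term, note that a plane not contained in the surface $F=0$ contributes $O(1)$ to $\nu_p(F)$, while any plane contributes $O(p^5)$. Thus $\nu_p(F)\ll p^3$ if $F$ has no linear factor. There are $O(p^{38})$ nonzero forms with a linear factor, and for these $\nu_p(F)\ll p^5$. Finally $\nu_p(0)\ll p^8$. Therefore
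\[
\|\check\phi\|_{1/\tau}=p^3\|\nu_p\|_{1/\tau}\ll p^3\big(p^3+p^{5-18\tau}+p^{8-56\tau}\big)\ll p^{32/5}.
\]
So the transform of each term of (\ref{g_conic}) has norm $O(1)$. Lemma \ref{lemma_sieve} applies with $\kappa=81/40$ and gives the bound $B^{56-243/40}=B^{n-3/40}$. This completes the proof of Proposition \ref{prop_conic}.

\section{Proof of Proposition \ref{prop_lines}}\label{sec_lines}

In this section $L$ is a line defined over $\Q$. Its height $H(L)$ is the determinant of the rank two lattice of integer vectors on the cone over $L$. Equivalently, $H(L)$ is the Euclidean length of a primitive integral Pl\"ucker vector of $L$. There are $O(T^4)$ lines with $H(L)\le T$, by \cite{Sch68}. Hence
\begin{equation}\label{converge}
\sum_LH(L)^{-9/2}<\infty.
\end{equation}

\subsection{Two bounds for the height of a line}

The first bound is a simple case of the arithmetic B\'ezout inequality.

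\begin{lemma}\label{lemma_bezout}
Let $K,K'$ be coprime integral forms of degrees $e,e'\le d$ that vanish on $L$. Then $H(L)\ll\|K\|^{e'}\|K'\|^{e}$.
\end{lemma}

\begin{proof}
Let $A,A'$ be linear forms with indeterminate coefficients. The resultant $\Res(K,K',A,A')$ is a nonzero polynomial in these indeterminates. Its coefficients are integers of size $O(\|K\|^{e'}\|K'\|^e)$. It vanishes whenever $A$ and $A'$ have a common zero on $L$. So it is divisible over $\Z$ by the primitive irreducible polynomial $A(v)A'(w)-A(w)A'(v)$, where $v,w$ is a basis for the lattice of $L$. The coefficients of this factor are the Pl\"ucker coordinates of $L$, and the lemma follows.
\end{proof}

The second bound needs only one form. It rests on a square factor of a restricted discriminant, of the same kind as the one used by Bhargava, Shankar and Wang \cite{BSW22}.

\begin{lemma}\label{lemma_height}
If $F\in\Lambda_L$ is nonsingular, then $H(L)\ll\|F\|^{2d}$.
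\end{lemma}

\begin{proof}
Let $L_0$ be the line $x_2=x_3=0$. For $F'\in V_{L_0}$, let $\mathcal R(F')$ be the resultant of the restrictions of $\partial_2F'$ and $\partial_3F'$ to $L_0$. These restrictions are two generic binary forms of degree $d-1$. So $\mathcal R$ is a primitive, absolutely irreducible form of degree $2(d-1)$ on $V_{L_0}$. It vanishes exactly when $F'$ is singular at a point of $L_0$.

If a form is singular at a point $x$, then by biduality the differential of $\Disc$ at that form annihilates every form vanishing at $x$; see \cite[Ch.~1, \S1]{GKZ94}. It follows that the restriction of $\Disc$ to $V_{L_0}$ vanishes, together with its first derivatives, on the hypersurface $\mathcal R=0$. Hence
\[
\Disc|_{V_{L_0}}=\mathcal R^2\mathcal K,
\]
where $\mathcal K$ has integer coefficients and degree $4(d-1)^3-4(d-1)=4d(d-1)(d-2)$.

Let $b\in\SL_4(\R)$ be upper triangular, with diagonal $2\times2$ blocks of determinants $\beta$ and $\beta^{-1}$. When $F'$ is replaced by $F'\circ b$, the first block changes the variables in the two binary forms, and the second block combines them linearly. So $\mathcal R$ is multiplied by $\beta^{(d-1)^2-(d-1)}$. As $\Disc$ is unchanged,
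\[
\mathcal K(F'\circ b)=\beta^{-2(d-1)(d-2)}\mathcal K(F').
\]
Choose $\gamma\in\SL_4(\Z)$ whose first two columns are a basis for the lattice of $L$. Write $\gamma=ob$, with $o\in\mathrm{SO}_4(\R)$ and $b$ upper triangular with positive diagonal. Then $\beta=H(L)$, and both $F\circ\gamma$ and $F\circ o$ vanish on $L_0$. Since $\mathcal K(F\circ\gamma)$ is a nonzero integer,
\[
1\le|\mathcal K(F\circ\gamma)|=H(L)^{-2(d-1)(d-2)}|\mathcal K(F\circ o)|
\ll H(L)^{-2(d-1)(d-2)}\|F\|^{4d(d-1)(d-2)}.\qedhere
\]
\end{proof}

\subsection{Successive minima}

Let $1\le\lambda_1\le\cdots\le\lambda_n$ be the successive minima of $\Lambda_L$ with respect to $\|\cdot\|$.

\begin{lemma}\label{lemma_minima}
Let $d\ge5$. Suppose that $N_L(B)>0$, and put $\mu_i=\min(\lambda_i,B)$. Then
\[
\mu_1\cdots\mu_{n-1}\gg H(L)^{9/2}.
\]
\end{lemma}

\begin{proof}
Let $F\in\Lambda_L$ be nonsingular with $\|F\|\le B$, so that $\mu_1=\lambda_1$. A shortest nonzero vector of $\Lambda_L$ has a primitive factor $K$, irreducible over $\Q$, that vanishes on $L$. Let $e=\deg K$. Then $\|K\|\ll\mu_1$, and the multiples of $K$ in $V_L$ form a space of dimension $m=\binom{d-e+3}3$. We have
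\[
N-m=\sum_{j=0}^{e-1}\binom{d-j+2}2\ge\binom{d+2}2+3(e-1).
\]
For $d\ge5$ and $e\le d$ it follows that
\begin{equation}\label{numerology}
n-1-m\ge\binom{d+1}2-4+3e\ge\frac{9e}2,\qquad\text{and we also have}\qquad n-1\ge9d.
\end{equation}

Among any $m+1$ independent vectors of $\Lambda_L$, one is coprime to $K$. So Lemma \ref{lemma_bezout} gives $H(L)\ll\mu_1^d\lambda_{m+1}^e$. We also have $H(L)\ll\mu_1^dB^e$. If $K\nmid F$, this follows from Lemma \ref{lemma_bezout}. If $K\mid F$, then $K$ is a scalar multiple of the irreducible form $F$; in this case $e=d$, and the bound follows from Lemma \ref{lemma_height} applied to $K$. Thus $H(L)\ll\mu_1^d\mu_{m+1}^e$. By (\ref{numerology}),
\[
\mu_1\cdots\mu_{n-1}\ge\mu_1^m\mu_{m+1}^{n-1-m}\ge\mu_1^{n-1-9e/2}\mu_{m+1}^{9e/2}\ge(\mu_1^d\mu_{m+1}^e)^{9/2}\gg H(L)^{9/2}.\qedhere
\]
\end{proof}

\subsection{Summing over lines}

Choose a basis $b_1,\ldots,b_n$ of $\Lambda_L$ with $\|\sum t_ib_i\|\asymp\max|t_i|\lambda_i$. In the coordinates $t_i$, the condition $\|F\|\le B$ defines a convex set of volume $c(L)B^n$ inside a box $|t_i|\ll B/\lambda_i$. In particular $c(L)\ll(\lambda_1\cdots\lambda_n)^{-1}$.

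The polynomial $\Disc$ is not identically zero on $V_L$, because the Fermat surface contains a complex line and all lines are projectively equivalent. So $\Lambda_L$ contains a nonsingular form of height $O(\lambda_n)$. Applying Lemma \ref{lemma_minima} with a large value of $B$, we find that for every $L$,
\begin{equation}\label{cL}
c(L)\ll\lambda_n^{-1}H(L)^{-9/2}.
\end{equation}
By (\ref{converge}), this proves that $c_d<\infty$.

We claim that, uniformly in $L$ and $B$,
\begin{equation}\label{uniform}
N_L(B)=c(L)B^n+O(B^{n-1}H(L)^{-9/2}).
\end{equation}
If $N_L(B)=0$, then $B\ll\lambda_n$, and (\ref{uniform}) follows from (\ref{cL}). Suppose that $N_L(B)>0$. By Davenport's lemma \cite{Dav51}, the number of integer points in our convex set differs from its volume by $O(\prod_{i<n}(1+B/\lambda_i))$. The same bound holds for the number of integer zeros of $\Disc$ in the box, since $\Disc$ is a nonzero polynomial of bounded degree in the $t_i$. By Lemma \ref{lemma_minima},
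\[
\prod_{i<n}\Big(1+\frac B{\lambda_i}\Big)\ll\frac{B^{n-1}}{\mu_1\cdots\mu_{n-1}}\ll B^{n-1}H(L)^{-9/2}.
\]
This proves (\ref{uniform}). Summing over $L$ by means of (\ref{converge}) gives Proposition \ref{prop_lines}.

\section{Concluding arguments}\label{sec_final}

Let $d\ge5$. We call a set of forms \emph{negligible} if it contains $O_\ep(B^{n-\delta+\ep})$ nonsingular integral forms of height at most $B$. By Proposition \ref{prop_invariant}, an invariant variety of degree at most $D$ and codimension at least $2d-6$ contains
\begin{equation}\label{high_codim}
O_D(B^{n-\delta})
\end{equation}
such forms. Indeed, for $d=5$ we have $6/65>3/40$, and for $d\ge6$ the value $R=2d-6$ satisfies $R+2R/(R+2)\ge d+3/2$.

\subsection{Surfaces with no line and no conic}

Suppose that $F$ is counted by $E_d(B)$, and that $X_F$ contains neither a line nor a plane conic over $\overline\Q$. By Proposition \ref{prop_cover}, $F$ lies on one of $O_\ep(B^\ep)$ invariant special varieties $Z$ of degree $O_\ep(1)$. The set $Z\cap U$ lies in a component of $\NL$. This component contains $F$, so it is neither of the two named in Theorem \ref{thm_GV}. Hence $Z$ has codimension at least $2d-6$. By (\ref{high_codim}), these forms are negligible.

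\subsection{Surfaces with two lines or two conics}

Let $\mathcal T\subset V$ be the Zariski closure of the set of forms that vanish on two distinct lines or on two distinct smooth conics. Its components are invariant, since $\GL_4$ is connected. We check that they have codimension at least $2d-6$.

Pairs of skew lines depend on $8$ parameters and impose $2d+2$ conditions. Pairs of incident lines depend on $7$ parameters and impose $2d+1$ conditions. In both cases the difference is $2d-6$.

Now let $C_1\ne C_2$ be smooth conics, and let $(A,Q)$ be the ideal of $C_1$. Vanishing on $C_1$ imposes $2d+1$ conditions. If the conics are not coplanar, the multiples of $A$ restrict to a space of dimension $2d-1$ on $C_2$. So there are at least $4d$ conditions, against $16$ parameters. If they are coplanar, the multiples of $Q$ restrict to a space of dimension $2d-3$ on $C_2$. So there are at least $4d-2$ conditions, against $13$ parameters. In both cases the difference is at least $4d-16\ge2d-6$.

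By (\ref{high_codim}), the set $\mathcal T$ is negligible.

\subsection{Completion of the proof}

Let $F\in V(\Z)$ be nonsingular and not in $\mathcal T$. If $X_F$ contains a smooth conic, then this conic is unique and hence defined over $\Q$. Such forms are negligible by Proposition \ref{prop_conic}. If $X_F$ contains a singular conic, then it contains a line. If it contains a line, then this line is unique and hence defined over $\Q$.

We have shown that, outside a negligible set, each form counted by $E_d(B)$ defines a surface with exactly one line, and that this line is rational. Conversely, a line on $X_F$ has self-intersection $2-d<0$, and so forces $\rho(F)\ge2$. A smooth surface of degree $d$ contains $O(1)$ lines, so the forms in $\mathcal T$ contribute $O(B^{n-\delta})$ to $\sum_LN_L(B)$. Therefore
\[
E_d(B)=\sum_LN_L(B)+O_\ep(B^{n-\delta+\ep}),
\]
and Theorem \ref{thm_main} follows from Proposition \ref{prop_lines}.

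\begin{remark}[The case $d=4$]\label{remark_quartic}
Here $N=35$. Propositions \ref{prop_cover} and \ref{prop_invariant}, with $R=1$, give $E_4(B)\ll_\ep B^{100/3+\ep}$, and a single line gives $E_4(B)\gg B^{30}$. We expect the lower bound to be the true order of magnitude. For quartics, however, every component of $\NL$ is a hypersurface. One would have to save $B^5$ on each of them, and our sieve does not do this.
\end{remark}

\end{document}
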